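# A pole-free strip for the Poincaré series of relatively Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Canary, Zhang and Zimmer proved that the Poincaré series of a relatively Anosov group diverges at its critical exponent δ. We prove that the series extends meromorphically to a half-plane Re s > δ − ε, where its only singularity is a simple pole at δ. We deduce orbital counting and equidistribution with a power-saving error term. We also show that the critical exponent depends real-analytically on the linear functional. We assume neither Zariski density nor torsion-freeness, and we place no restriction on the peripheral subgroups.

## 1. Introduction

We use the notation of [CZZ]. Thus $\mathsf G$ is a connected semisimple Lie group with finite center and no compact factors, and $\theta$ is a nonempty symmetric set of simple roots. We write $\mathcal F_\theta$ for the flag manifold, $\kappa_\theta$ for the partial Cartan projection, and $U_\theta(g)\in\mathcal F_\theta$ for the Cartan flag of $g$. For a discrete group $\Gamma\subset\mathsf G$ and $\phi\in\mathfrak a_\theta^*$, put
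$$|\gamma|=\phi(\kappa_\theta(\gamma)),\qquad Q(s)=\sum_{\gamma\in\Gamma}e^{-s|\gamma|}.$$
Let $\delta=\delta^\phi(\Gamma)$ be the critical exponent of $Q$.

### Previous results

Let $\Gamma$ be relatively $\mathsf P_\theta$-Anosov, with $\delta<\infty$.

* The main theorem of [CZZ] states that $Q(\delta)=\infty$. Consequently there is a unique $\phi$-Patterson–Sullivan measure $\mu_\phi$ of dimension $\delta$.
* Kim–Oh [KO] and Blayac–Canary–Zhu–Zimmer [BCZZ] proved that the Bowen–Margulis–Sullivan measure is finite and mixing. Canary–Zhang–Zhu–Zimmer [CZZZ] obtained the asymptotics of $\#\{\gamma:|\gamma|\le T\}$; see the account in [ELO, §1].
* Kim–Oh–Zimmer [KOZ] and Reyes–Wang [RW] proved that the Manhattan hypersurface $\{\phi:\delta^\phi(\Gamma)=1\}$ is $C^1$.

More is known for special classes.

* For Anosov groups, the Manhattan hypersurface is analytic (see [Sa]). In the torsion-free case the Poincaré series continues meromorphically [GLW]. Under irreducibility or Zariski density assumptions, conjugacy classes can be counted with a power saving [DMS, CS].
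* For geometrically finite real hyperbolic manifolds, exponential error terms are available; see [Na, LP].
* Certain cusped representations of Fuchsian groups have been treated by thermodynamic formalism [BCKM, KOP]. For the Zariski dense ones covered by [KOP], Edwards–Lee–Oh [ELO] count in Euclidean balls with relative error $O(T^{-\eta})$.

### New results

**Theorem A.** *Let $\Gamma\subset\mathsf G$ be a non-elementary relatively $\mathsf P_\theta$-Anosov group, and let $\phi\in\mathfrak a_\theta^*$ satisfy $\delta=\delta^\phi(\Gamma)<\infty$. There are $\varepsilon,A,c_\phi>0$ such that the following hold.*

1. *$Q$ extends meromorphically to $\operatorname{Re}s>\delta-\varepsilon$. Its only pole there is a simple pole at $\delta$, with residue $\delta c_\phi$. Moreover $|Q(s)|\le A|s|^A$ when $\delta-\varepsilon<\operatorname{Re}s\le\delta+1$ and $|\operatorname{Im}s|\ge1$.*
2. *We have*
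$$\#\{\gamma\in\Gamma:\phi(\kappa_\theta(\gamma))\le T\}=c_\phi e^{\delta T}+O(e^{(\delta-\varepsilon)T}).$$
*More generally, for every Lipschitz function $f$ on $\mathcal F_\theta$,*
$$\sum_{|\gamma|\le T}f(U_\theta(\gamma))=c_\phi e^{\delta T}\int f\,d\mu_\phi+O(\|f\|_{\rm Lip}\,e^{(\delta-\varepsilon)T}).$$
3. *The functions $\phi\mapsto\delta^\phi(\Gamma)$ and $\phi\mapsto c_\phi$ are real analytic on the open cone where $\delta^\phi(\Gamma)<\infty$. In particular, the Manhattan hypersurface is real analytic.*

To my knowledge, all three statements are new for general relatively Anosov groups. Part (1) strengthens the divergence theorem, which we do not use. Part (2) adds a power saving to the known asymptotics. Part (3) improves $C^1$ to analytic. The constant $\varepsilon$ is not explicit.

We prove a more general statement. Its hypotheses, given in §2.2, express positivity on the limit cone and a growth gap at infinity.

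**Theorem B.** *Let $\Gamma$ be a non-elementary $\mathsf P_\theta$-transverse group, and let $\phi$ satisfy (H1) and (H2). Then (1) and (2) hold, and (3) holds in a neighborhood of $\phi$.*

### Method and credit

In §§3–4 we factor the elements of $\Gamma$ uniquely over a countable alphabet whose critical exponent is smaller than $\delta$. The growth gap used here is an analogue of growth tightness [ACT, Y]. The construction adapts the "nice sets" of one-dimensional dynamics [RL]. The factorization gives a renewal formula for $Q$, as in Lalley's work [La].

In §6 we prove non-integrability estimates for the $\phi$-cross-ratio at every scale. They come from the fact that its derivatives, after clearing denominators, lie in a finite-dimensional space.

In §7 we apply Dolgopyat's method [D], measuring distance by the cross-ratio itself. For related choices of scale, and for the use of recurrence to good scales, see [TZ, LPS].

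## 2. Preliminaries

Throughout, $\Gamma$ is non-elementary and $\mathsf P_\theta$-transverse, with limit set $\Lambda$. Thus $a(g):=\min_{\alpha\in\theta}\alpha(\kappa(g))$ tends to infinity on $\Gamma$, and distinct points of $\Lambda$ are transverse. Let $\overline\Gamma=\Gamma\cup\Lambda$ be the compactification of [CZZ, Lemma 4.1].

The action on $\Lambda$ is a minimal convergence action, and $\Lambda$ is perfect [CZZ, Proposition 4.2]. Hence finitely many translates of any neighborhood of a point of $\Lambda$ cover $\overline\Gamma$. As for any convergence group, a nonempty closed subset of $\Lambda$ that is invariant under a non-elementary subgroup contains the limit set of that subgroup.

For $W\subset\Gamma$ put $\delta(W)=\inf\{s>0:\sum_{\gamma\in W}e^{-s|\gamma|}<\infty\}$. The letters $c,C$ denote positive constants that may change from line to line.

### 2.1. Contraction estimates

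We use the Tits representations; see [GGKW, §3]. For $\alpha\in\theta$ there is a representation $\rho_\alpha$ of $\mathsf G$ on a Euclidean space $\mathsf V_\alpha$, whose highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight $\omega_\alpha$. There are also equivariant analytic maps $x\mapsto x_\alpha\in\mathbb P(\mathsf V_\alpha)$ and $x\mapsto x^\alpha\in\mathbb P(\mathsf V_\alpha^*)$ on $\mathcal F_\theta$. They have the following properties.

* We have $\log\|\rho_\alpha(g)\|=\chi_\alpha(\kappa(g))$. The ratio of the second singular value to the first is $e^{-\alpha(\kappa(g))}$.
* If $a(g)>0$, the leading term of the singular value decomposition of $\rho_\alpha(g)$ has image $U_\theta(g)_\alpha$ and kernel $\ker U_\theta(g^{-1})^\alpha$.
* The map $x\mapsto(x_\alpha)_\alpha$ is an embedding. Flags $x,y$ are transverse if and only if $y^\alpha(x_\alpha)\ne0$ for all $\alpha\in\theta$.

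The dual representations have the corresponding properties for the opposite roots. Write $\phi=\sum_{\alpha\in\theta} c_\alpha\chi_\alpha$.

For $\gamma\in\Gamma$ put $A_\alpha(\gamma)=\rho_\alpha(\gamma)\rho_\alpha(\gamma)^{\top}/\|\rho_\alpha(\gamma)\|^2$. For a flag $x$, let $A_\alpha(x)$ be the orthogonal projection onto $x_\alpha$. Define
$$d(x,x')=\max_\alpha\|A_\alpha(x)-A_\alpha(x')\|,\qquad \sigma(g,x)=\tfrac12\sum_\alpha c_\alpha\log\|\rho_\alpha(g)A_\alpha(x)\rho_\alpha(g)^\top\|.$$
Then $d$ is a continuous pseudometric on $\overline\Gamma$. It separates each point of $\Lambda$ from all other points, so balls about such a point form a neighborhood basis. On $\mathcal F_\theta$ it is bi-Lipschitz to a Riemannian distance.

The matrix $A_\alpha(gx)$ is $\rho_\alpha(g)A_\alpha(x)\rho_\alpha(g)^\top$ divided by its norm. Hence each $g$ and each $\sigma(g,\cdot)$ is Lipschitz, and
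$$\sigma(gh,x)=\sigma(g,hx)+\sigma(h,x),\qquad \sigma(g,\gamma)=|g\gamma|-|\gamma|.$$

**Lemma 2.1.** *For each $t>0$ there is $C$ such that, if $g\in\Gamma$ and $x,x'\in\overline\Gamma$ are at distance at least $t$ from $g^{-1}$, then*
$$d(gx,g)\le Ce^{-a(g)},\qquad d(gx,gx')\le Ce^{-a(g)}d(x,x'),$$
$$\big|\sigma(g,x)-|g|\big|\le C,\qquad |\sigma(g,x)-\sigma(g,x')|\le Cd(x,x').$$

*Proof.* We may discard finitely many $g$. Write $\hat g=\rho_\alpha(g)/\|\rho_\alpha(g)\|=uv^\top+O(e^{-a(g)})$, with $u,v$ the leading unit singular vectors.

We claim that $v^\top A_\alpha(x)v\ge c(t)>0$. Otherwise, along a sequence, $g^{-1}\to y\in\Lambda$ and $x\to z\ne y$, and the form $A_\alpha(z)$ vanishes on $y^\alpha$. This is impossible for $z\in\Gamma$ by positive definiteness, and for $z\in\Lambda$ by transversality.

On the set of matrices with $\|A\|\le1$ and $v^\top Av\ge c(t)$, we therefore have
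$$\hat gA\hat g^\top=(v^\top Av)\,(uu^\top+\mathcal E(A)),$$
where $\mathcal E$ has supremum and Lipschitz constant $O(e^{-a(g)})$. Since $A_\alpha(g)=uu^\top+O(e^{-a(g)})$, the four estimates follow. ∎

In particular, $|gh|=|g|+|h|+O_t(1)$ when $d(g^{-1},h)\ge t$. Also, for fixed $f\in\Gamma$, we have $d(gf,g)\to0$ and $|gf|=|g|+O(1)$ as $g\to\infty$.

### 2.2. The hypotheses

**(H1)** We have $0<\delta<\infty$, and $\|\kappa_\theta(\gamma)\|\le C|\gamma|+C'$ on $\Gamma$ for some $C,C'>0$.

**(H2)** There are a set $\mathcal A\subset\Gamma$ with $\delta(\mathcal A)<\delta$, a finite set $F_0\subset\Gamma$, and $\varepsilon_0>0$ with the following property. Every $\gamma\in\Gamma$ has an expression $a_1\cdots a_n$, with $a_i\in\mathcal A$, in which any adjacent, possibly empty, subproducts $u=a_{i+1}\cdots a_j$ and $v=a_{j+1}\cdots a_k$ satisfy
$$d(u^{-1},v)\ge\varepsilon_0\quad\text{or}\quad u,v\in F_0.$$

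By (H1), $|\gamma|\to+\infty$ on $\Gamma$. Also by (H1), a small change of $\phi$ changes $|\cdot|$ by a factor close to $1$, up to a bounded error. So the two hypotheses together are open in $\phi$.

**Lemma 2.2.** *Under the assumptions of Theorem A, (H1) and (H2) hold. Hence Theorem B implies Theorem A.*

*Proof.* By [CZZ, Theorem 10.1], $\delta<\infty$ implies that $\phi$ is positive on the nonzero vectors of the limit cone. This gives the inequality in (H1). Also $\delta>0$, since $\Gamma$ contains a nonabelian free group.

Let $\mathcal A$ be the union of an adapted finite generating set and the finitely many peripheral subgroups $P$ defining the relative structure. By [CZZ, Corollary 7.2], $\delta(P)<\delta$ for each of them. So $\delta(\mathcal A)<\delta$.

Take a geodesic from the identity to $\gamma$ in the Groves–Manning cusp space. Let $\gamma_0,\dots,\gamma_n$ be its successive vertices in $\Gamma$, and put $a_i=\gamma_{i-1}^{-1}\gamma_i\in\mathcal A$. For adjacent subproducts $u,v$, the identity lies on a geodesic from $u^{-1}$ to $v$.

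If (H2) failed, there would be such pairs with $u_n^{-1}$ and $v_n$ converging to the same point of $\Lambda$. By [CZZ, Proposition 4.3], convergence to a boundary point of the cusp space implies convergence in $\overline\Gamma$ to its image under the limit map. That map is injective, so the two sequences converge to the same boundary point of the cusp space. This is impossible, since their Gromov product at the identity is zero. ∎

From now on we assume only (H1) and (H2).

### 2.3. A manifold containing the limit set

Let $\rho=(\rho_\alpha)$, and let $\mathsf H^\circ$ be the identity component, in the usual topology, of the Zariski closure of $\rho(\Gamma)$. It has finite index in that closure. It lies in $\rho(\mathsf G)$, because $\rho(\mathsf G)$ is the identity component of a real algebraic group. Since the action is algebraic, the orbits of $\mathsf H^\circ$ in $\mathcal F_\theta$ are locally closed analytic submanifolds.

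The finite-index subgroup $\Gamma\cap\rho^{-1}(\mathsf H^\circ)$ acts minimally on $\Lambda$. So the $\mathsf H^\circ$-orbits of any two points of $\Lambda$ have the same closure. Being open in that closure, they coincide. Thus $\Lambda$ lies in a single orbit $M$, which is a connected $\Gamma$-invariant analytic manifold.

Fix distinct $x_0,y_0\in\Lambda$ whose common stabilizer $E\subset\Gamma$ is finite. To see that such points exist, suppose infinitely many elements fix two distinct points of $\Lambda$. By Lemma 2.1, one of these elements strictly contracts a neighborhood of one of the two points, which is then an isolated fixed point of that element. Only countably many points of $\Lambda$ arise in this way, and $\Lambda$ is uncountable.

Replace $d$ by the bi-Lipschitz equivalent pseudometric $\max_{e\in E}d(e\,\cdot,e\,\cdot)$. It is $E$-invariant, and Lemma 2.1 and (H2) remain valid. Finally, choose closed analytic coordinate balls $M^+,M^-\subset M$ centered at $x_0,y_0$, so small that every point of $M^+$ is transverse to every point of $M^-$.

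## 3. A growth gap

For neighborhoods $B$ of $x_0$ and $V$ of $y_0$ in $\overline\Gamma$, put
$$W(V,B)=\Gamma\setminus\{gh:\ g,h\in\Gamma,\ g^{-1}\in V,\ h\in B\}.$$

**Proposition 3.1.** $\delta(W(V,B))<\delta$.

*Proof.* Write $W=W(V,B)$.

*Step 1: the series over $W$ converges at $\delta$.* Shrinking $V$ and $B$ enlarges $W$. So we may assume that $B=B(x_0,3t)$ and that $V$ is at positive distance from $B$. Put $B^*=B(x_0,t)$. Choose a finite $F\subset\Gamma$ with $FV=FB^*=\overline\Gamma$. For $w\in W$, choose $f_w\in F$ such that $g_w=wf_w$ has inverse in $V$.

Suppose that $g_wB^*$ meets $g_{w'}B^*$, and let $k=g_w^{-1}g_{w'}$. Then $kB^*$ meets $B^*$. By Lemma 2.1, for $k$ outside a fixed finite set, one of $k^{\pm1}$ lies in $B(x_0,2t)$. Enlarging that finite set, we get $kF^{-1}\subset B$ or $k^{-1}F^{-1}\subset B$. In the first case $w'=g_w(kf_{w'}^{-1})\notin W$, and in the second case $w\notin W$. So $k$ lies in a fixed finite set, and the sets $g_wB^*$, $w\in W$, have bounded multiplicity.

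For $\delta<s<\delta+1$, let $m_s$ be the finite measure giving mass $e^{-s|\gamma|}$ to each $\gamma\in\Gamma$. Uniformly in $s$,
$$m_s(B^*)\sum_{w\in W}e^{-s|w|}\le C\sum_{w\in W}m_s(g_wB^*)\le C'm_s(\Gamma)\le C''m_s(B^*).$$
Divide by $m_s(B^*)$ and let $s\downarrow\delta$.

*Step 2: subproducts.* Fix the expressions given by (H2). We claim that all subproducts of elements of $W$ lie in one set $W'=W(V',B')$.

Otherwise there are $\gamma_n=u_nb_nv_n\in W$, cut into three subproducts, with $b_n=g_nh_n$, $g_n^{-1}\to y_0$ and $h_n\to x_0$. Lemma 2.1 gives
$$|b_n|\to\infty,\qquad d(b_n,g_n)\to0,\qquad d(b_n^{-1},h_n^{-1})\to0.$$
By (H2), $d(u_n^{-1},g_n)$ and $d(h_n^{-1},v_n)$ are eventually at least $\varepsilon_0/2$. Applying Lemma 2.1 again, we get $(u_ng_n)^{-1}\to y_0$ and $h_nv_n\to x_0$. This contradicts $\gamma_n\in W$.

*Step 3: conclusion.* There is $C_0\ge 0$ with $|uv|\ge|u|+|v|-C_0$ for all adjacent subproducts. For $L>0$ let
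$$\mathcal B=\{b\in W':\ |b|>L,\ b=b'a\text{ for some }a\in\mathcal A\text{ and some }b'\text{ with }|b'|\le L\}.$$
By Step 1 applied to $W'$, we can choose $L$ so that $\sum_{b\in\mathcal B}e^{-s(|b|-C_0)}<1$ at $s=\delta$. The set $\mathcal B$ lies in finitely many translates of $\mathcal A$, so $\delta(\mathcal B)<\delta$. The inequality therefore persists at some $s<\delta$.

Given $\gamma\in W$, repeatedly cut off the shortest initial subproduct with $|\cdot|>L$. This gives $\gamma=b_1\cdots b_nb'$ with $b_i\in\mathcal B$, $|b'|\le L$, and
$$|\gamma|\ge|b'|+\sum_i(|b_i|-C_0).$$
Hence $\sum_We^{-s|\gamma|}$ is bounded by a convergent geometric series. ∎

## 4. Unique factorization

For an alphabet $S$, write $S^*=\bigsqcup_{n\ge0}S^n$ and $\Sigma=S^{\mathbb N}$.

**Proposition 4.1.** *There are compact neighborhoods $X$ of $x_0$ and $X^-$ of $y_0$ in $\overline\Gamma$, with $X\cap\Lambda\subset\operatorname{int}M^+$ and $X^-\cap\Lambda\subset\operatorname{int}M^-$. There are also nonempty subsets $S\subset S_0$ and $R\subset R_0$ of $\Gamma$, with $R\subset X$, such that the following hold.*

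* *(a) The map $(g,w,z)\mapsto gwz$ is a bijection $S_0\times S^*\times R\to\Gamma\setminus R_0$.*
* *(b) $\delta_0:=\delta(S_0\cup R_0)<\delta$.*
* *(c) For $g\in S$, the maps $g:X\to X$ and $g^{-1}:X^-\to X^-$ are well defined and $\frac12$-Lipschitz. Moreover $|g|\ge1$, $\sigma(g,\cdot)\ge1$ on $X$, and $\sigma(g^{-1},\cdot)\ge1$ on $X^-$.*
* *(d) The estimates of Lemma 2.1 hold uniformly for $g\in S_0$ and $x,x'\in X$.*
* *(e) Define $\pi:\Sigma\to X\cap\Lambda$ by $\pi(\omega)=\lim\omega_1\cdots\omega_nx_0$. Then $X_\infty:=\overline{\pi(\Sigma)}$ contains a neighborhood of $x_0$ in $\Lambda$.*

*Proof.* Put $4\epsilon=d(x_0,y_0)$. For a small $r>0$, let $B_j=B(x_0,jr)$ and $V_j=B(y_0,jr)$. These balls are $E$-invariant. We take $r$ small enough that $B_3\cap\Lambda\subset\operatorname{int}M^+$ and $V_3\cap\Lambda\subset\operatorname{int}M^-$.

*Returns.* Call $k\in\Gamma\setminus E$ a *return* if $kB_3$ meets $B_3$ and $kV_3$ meets $V_3$. Call a return *forward* if $d(k,x_0)<\epsilon$ and $d(k^{-1},y_0)<\epsilon$. As $r\to0$, the returns leave every finite subset of $\Gamma$.

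For small $r$ and any return $k$, exactly one of $k^{\pm1}$ is forward. Indeed, suppose $d(k^{-1},x_0)\ge2\epsilon$. Lemma 2.1 for $k$ on $B_3$ puts $k$ near $x_0$. The same lemma for $k^{-1}$ on $V_3$ then puts $k^{-1}$ near $y_0$. The remaining case, $d(k^{-1},y_0)\ge2\epsilon$, is symmetric.

By Lemma 2.1, we can fix $r$ so small that every forward return $k$ has these properties:

* $k|_{B_3}$ and $k^{-1}|_{V_3}$ are $\frac1{20}$-Lipschitz, so their images have diameter less than $r/2$;
* $|k|\ge1$, $\sigma(k,\cdot)\ge1$ on $B_3$, and $\sigma(k^{-1},\cdot)\ge1$ on $V_3$;
* $|gk|>|g|$ whenever $d(g^{-1},y_0)<\epsilon$.

Let $\mathcal R$ be the set of forward returns $k$ for which $kV_1$ meets $V_1$. Then $E\mathcal R=\mathcal R$, and $k^{-1}V_3\subset V_2$ for $k\in\mathcal R$.

*Chains are small.* Let $\mathcal K\subset\mathcal R$ be finite, and suppose that the intersection graph of the sets $k'B_2$, $k'\in\mathcal K$, is connected. We claim that their union lies in $kB_3$, where $k\in\mathcal K$ minimizes $|k|$.

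We use induction on $\#\mathcal K$. Remove the elements of $kE$, all of which give the set $kB_2$. The union over each remaining component meets $kB_2$. By induction it lies in $k'B_3$ for some $k'$ in that component.

Put $j=k^{-1}k'\notin E$. Then $jB_3$ meets $B_2$, and $j$ sends $k'^{-1}y_0\in V_2$ to $k^{-1}y_0\in V_2$. So $j$ is a return. If $j^{-1}$ were forward, then $|k|=|k'j^{-1}|>|k'|$, contrary to the choice of $k$. So $j$ is forward. Hence $jB_3\subset B_3$, that is, $k'B_3\subset kB_3$. This proves the claim.

Let $U$ be the union of $B_1$ and all sets $kB_2$, $k\in\mathcal R$, that can be joined to $B_1$ by a finite chain of such sets with consecutive members intersecting. By the claim, $B_1\subset U\subset B_{3/2}$. Also $EU=U$, and
$$k\in\mathcal R,\quad kU\cap U\ne\emptyset\quad\Longrightarrow\quad kB_2\subset U.\tag{4.1}$$
Put $X=\overline U$ and $X^-=\overline{V_2}$.

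*A nested family.* Let $\mathcal G=\{g\in\Gamma:g^{-1}\in V'\}$, where $V'\subset V_1$ is a small ball about $y_0$. If $V'$ is small enough, every $g\in\mathcal G$ with $gU\cap U\neq\emptyset$ belongs to $\mathcal R$. Indeed, as $g^{-1}\to y_0$ through such elements, Lemma 2.1 gives $d(g,U)\to0$, and then $g^{-1}y_0\to y_0$.

Suppose that $g,h\in\mathcal G$ and that $gU$ meets $hU$. The element $k=g^{-1}h$ sends $h^{-1}\in V_1$ to $g^{-1}\in V_1$. So either $k\in E$, or one of $k^{\pm1}$ lies in $\mathcal R$. If $k\in E$, then $gU=hU$. If $k\in\mathcal R$, then $hU\subset gU$ by (4.1), and $|h|>|g|$. The third case is symmetric.

Thus any two sets $gU$, $g\in\mathcal G$, are nested or disjoint, and each lies in only finitely many others. Let $S_0\subset\mathcal G$ contain one representative for each maximal set. Put
$$S=\{g\in S_0:gU\cap U\ne\emptyset\},\qquad R_0=\Gamma\setminus\bigcup_{g\in S_0}gU,\qquad R=R_0\cap U.$$
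Then $S\subset\mathcal R$, and (c) and (d) hold. Moreover,
$$\Gamma=R_0\sqcup\bigsqcup_{g\in S_0}g(U\cap\Gamma),\qquad U\cap\Gamma=R\sqcup\bigsqcup_{g\in S}g(U\cap\Gamma).$$
Iterating the second identity terminates for each element, because $|g\gamma|\ge|\gamma|+1$ for $g\in S$ and $\gamma\in U\cap\Gamma$. This proves (a) and shows that $R\ne\emptyset$.

*Proof of (b).* We have $R_0\subset W(V',B_1)$. By Proposition 3.1, it suffices to show that $S_0$ also lies in some $W(V'',B'')$.

If it does not, there are $g_n=g_n'h_n\in S_0$ with $g_n'^{-1}\to y_0$ and $h_n\to x_0$. Then $d(h_n^{-1},g_n^{-1})\to0$, so $h_n^{-1}$ stays away from $U$. Hence $h_n\to x_0$ uniformly on $U$. For large $n$ we get $g_n'\in\mathcal G$ and $g_nU\subsetneq g_n'U$, contradicting maximality.

*Proof of (e).* Let $O\subset B_1$ be a ball about a point of $\Lambda$. Finitely many translates of $O$ cover $\Gamma$, so $\delta(O\cap\Gamma)=\delta$. For each $n$, the set $\bigcup_{k<n}S^kR$ has exponent at most $\delta_0$, by (d). So $O$ meets $wU$ for some $w\in S^n$. In particular $S\ne\emptyset$. The set $wX$ meets $X_\infty$ and has diameter $O(2^{-n})$. It follows that $B_1\cap\Lambda\subset X_\infty$. ∎

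## 5. Transfer operators and analyticity

For $\operatorname{Re}s>\delta_0$, $f\in\operatorname{Lip}(X)$ and $x\in X$, define
$$\mathcal L_sf(x)=\sum_{g\in S}e^{-s\sigma(g,x)}f(gx),\qquad u_s(x)=\sum_{g\in S_0}e^{-s\sigma(g,x)},\qquad \ell_s(f)=\sum_{z\in R}e^{-s|z|}f(z).$$
By Proposition 4.1, these are holomorphic families of operators, vectors and functionals for the Banach space $\operatorname{Lip}(X)$. For real $s>\delta_0$, unique factorization gives the following identity in $(0,\infty]$:
$$Q(s)=\sum_{\gamma\in R_0}e^{-s|\gamma|}+\sum_{n\ge0}\ell_s(\mathcal L_s^nu_s).\tag{5.1}$$

We recall the usual Perron–Frobenius argument. Fix a real $s>\delta_0$, and let $C$ bound the Lipschitz constants of $\sigma(g,\cdot)$ for $g\in S$. Consider the positive functions $h$ with $h(x_0)=1$ and $\operatorname{Lip}(\log h)\le2Cs$. They form a compact convex subset of $C(X)$, preserved by $h\mapsto\mathcal L_sh/\mathcal L_sh(x_0)$. Schauder's theorem gives such an $h$ with $\mathcal L_sh=\lambda(s)h$.

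For $w\in S^n$ put
$$p_w(x)=\lambda(s)^{-n}e^{-s\sigma(w,x)}\frac{h(wx)}{h(x)},\qquad P_bf(x)=\sum_{g\in S}p_g(x)e^{-ib\sigma(g,x)}f(gx),\qquad P=P_0.$$
Then $\sum_{w\in S^n}p_w=1$, and $P_b$ is conjugate to $\lambda(s)^{-1}\mathcal L_{s+ib}$. By contraction, $\sigma(w,\cdot)$ and $\log p_w$ are Lipschitz uniformly in $w\in S^*$. Hence
$$\|P_b^nf\|_\infty\le\|f\|_\infty,\qquad \operatorname{Lip}(P_b^nf)\le C(1+|b|)\|f\|_\infty+2^{-n}\operatorname{Lip}(f).\tag{5.2}$$
The inclusion $\operatorname{Lip}(X)\subset C(X)$ is compact. By Hennion's theorem [He], (5.2) therefore implies that $P_b$ has essential spectral radius at most $1/2$. It also implies that $P_b$ is power bounded.

Suppose $Pf=\zeta f$ with $|\zeta|=1$ and $f\ne0$. At a maximum point $x$ of $|f|$, we must have $f(wx)=\zeta^nf(x)$ for all $w\in S^n$. Taking $w=g^n$ gives $\zeta=1$. Contraction then gives $f=P^nf\to f(x)$, so $f$ is constant.

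Thus $\lambda(s)$ is a simple, isolated, strictly dominant eigenvalue of $\mathcal L_s$. There are a probability measure $\nu$ on $X_\infty$ and $\vartheta<1$ with
$$\Big\|P^nf-\int f\,d\nu\Big\|_{\rm Lip}\le C\vartheta^n\|f\|_{\rm Lip}.\tag{5.3}$$

By analytic perturbation theory, $\lambda$ is analytic. By (5.1), $Q(s)<\infty$ if and only if $\lambda(s)<1$. Since $\delta>\delta_0$, it follows that $\lambda(\delta)=1$. **From now on $h,p_w,P_b,\nu$ refer to $s=\delta$.**

The spectral projection at $s=\delta$ is $\Pi f=h\int(f/h)\,d\nu$, and
$$\lambda'(\delta)=-\int\sum_{g\in S}p_g\,\sigma(g,\cdot)\,d\nu\le-1.$$
For $\operatorname{Re}s>\delta$, formula (5.1) reads
$$Q(s)=\sum_{\gamma\in R_0}e^{-s|\gamma|}+\ell_s\big((1-\mathcal L_s)^{-1}u_s\big).\tag{5.4}$$
So $Q$ is meromorphic near $\delta$, with a simple pole of residue
$$\delta c_\phi:=\ell_\delta(\Pi u_\delta)/|\lambda'(\delta)|>0.\tag{5.5}$$

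**Proof of part (3).** Keep the factorization fixed, and replace $s\phi$ by a complex linear functional $\psi$ near $\delta\phi$. The cocycle is linear in $\psi$, and Lemma 2.1 applies to each $\chi_\alpha$. By (H1), $\operatorname{Re}\psi(\kappa_\theta(g))\ge s_1|g|-C$ for some $s_1>\delta_0$. So $\mathcal L$, $u$, $\ell$ and the sum over $R_0$ are holomorphic in $\psi$. Hence so are $\lambda$ and $\Pi$.

For real $\phi'$ near $\phi$, formula (5.1) shows that $\delta^{\phi'}(\Gamma)$ is the solution $s$ near $\delta$ of $\lambda(s\phi')=1$. By the implicit function theorem, it is analytic in $\phi'$. By (5.5), so is $c_{\phi'}$. Since $\phi\mapsto\delta^\phi(\Gamma)$ is homogeneous of degree $-1$, the value $1$ is regular, and its level set is an analytic hypersurface. ∎

## 6. The cross-ratio at every scale

For transverse flags, using unit representatives, put
$$\langle y|x\rangle=\sum_\alpha c_\alpha\log|y^\alpha(x_\alpha)|.$$
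With $\sigma^*(g,y)=\sum_\alpha c_\alpha\log\|y^\alpha\circ\rho_\alpha(g)\|$, we have
$$\langle y|gx\rangle+\sigma(g,x)=\langle g^{-1}y|x\rangle+\sigma^*(g,y).\tag{6.1}$$
Define
$$F_{y,y'}(x)=\langle y|x\rangle-\langle y'|x\rangle,\qquad\Delta(y,y';x,x')=F_{y,y'}(x)-F_{y,y'}(x').$$
By (6.1), $\Delta$ is $\mathsf G$-invariant.

By contraction, each $g\in S$ has fixed points $g^+\in X_\infty$ and $g^-\in X^-\cap\Lambda$. Applying $g^{\pm n}$ to elements of $\Gamma$ in $X$ and $X^-$ shows that $g^{\pm n}\to g^\pm$ in $\overline\Gamma$. Fix $g_*\in S$, and put
$$y_*=g_*^-,\qquad Y=\overline{\{w^{-1}y_*:w\in S^*\}}\subset X^-\cap\Lambda.$$

**Lemma 6.1.** *An analytic function on $\operatorname{int}M^+$ that vanishes on $X_\infty$ is zero. The same holds for $M^-$ and $Y$.*

*Proof.* Embed $\mathcal F_\theta$ in $\mathbf P=\prod_\alpha\big(\mathbb P(\mathsf V_\alpha)\times\mathbb P(\mathsf V_\alpha^*)\big)$. We first show that the Zariski closures $Z$ of $X_\infty$ and $Z'$ of $Y$ both contain $M$.

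The Zariski closure of $\Lambda$ is $\mathsf H^\circ$-invariant, so it contains $M$. By Proposition 4.1(e), finitely many $\Gamma$-translates of $Z$ cover $\Lambda$, and hence cover $M$. One of them has interior in $M$, so it contains the connected analytic manifold $M$. As $M$ is $\Gamma$-invariant, $M\subset Z$.

For $g\in S$ we have $g^{-1}Z'\subset Z'$, and equality follows from the descending chain condition. So $Z'$ is invariant under the group generated by $S$. The limit set of that group contains the infinite set $X_\infty$. Thus $Z'\supset X_\infty$, and so $Z'\supset M$.

Now let $f$ vanish on $X_\infty$, and take $g=g_*$. In each $\mathsf V_\alpha$ and $\mathsf V_\alpha^*$, the normalized powers of $g$ accumulate only on rank-one maps, with image determined by $g^+$ and kernel determined by $g^-$. The complements of these kernels give an affine chart $\mathcal O\subset\mathbf P$ that contains $X_\infty$. With $g^+$ as origin, $g$ acts linearly on $\mathcal O$, and its powers tend to zero.

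Write $\mathcal O=\bigoplus_j\mathcal O_j$, where the eigenvalues of $g$ on $\mathcal O_j$ have modulus $e^{-t_j}<1$. Give the coordinates on $\mathcal O_j$ weight $t_j$. Extend $f$ to an analytic germ at the origin of $\mathcal O$. Group its Taylor series as $\sum_tf_t$, where $f_t$ is a weighted homogeneous polynomial of weight $t$. The weights form a discrete subset of $[0,\infty)$.

Fix $x\in X_\infty$. For every weight $t$,
$$f_t(g^nx)=e^{-tn}\sum_iq_i(n)\zeta_i^n,\qquad\sum_{t'>t}f_{t'}(g^nx)=o(e^{-tn}),$$
where the $q_i$ are polynomials and the $\zeta_i$ are distinct numbers of modulus one. A finite sum $\sum_i q_i(n)\zeta_i^n$ that tends to zero vanishes identically. Since $f(g^nx)=0$ for large $n$, induction on $t$ gives $f_t(g^nx)=0$ for all $n\ge0$.

So each $f_t$ vanishes on $X_\infty$, and hence on $M\cap\mathcal O$. Thus $f$ vanishes near $g^+$ in $M$, and therefore on $\operatorname{int}M^+$. For $Y$, use $g_*^{-1}$ in place of $g_*$. ∎

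Give $M$ a Riemannian metric induced from $\mathcal F_\theta$, and write $\|dF\|=\sup_{M^+}|dF|$.

**Lemma 6.2.** *There are $c,C,t_0,m_0>0$ such that every $F=F_{y,y'}$ with $y,y'\in M^-$ satisfies*

* *(i) $\|dF\|\le C\operatorname{osc}_{X_\infty}F$;*
* *(ii) $\sup_{B_M(x,t)}|dF|\ge ct^{m_0}\|dF\|$ for $x\in X_\infty$ and $0<t\le t_0$, and these balls lie in $M^+$.*

*The analogue of (i) holds for the functions $y\mapsto\langle y|x\rangle-\langle y|x'\rangle$ on $M^-$, where $x,x'\in M^+$, with $Y$ in place of $X_\infty$.*

*Proof.* Put $q_y(x)=\prod_\alpha y^\alpha(x_\alpha)^2$. Each factor is a linear function of $A_\alpha(x)$. Therefore
$$\Omega_{y,y'}=q_yq_{y'}\,dF_{y,y'}$$
extends to an analytic one-form on $M$ that lies in a fixed finite-dimensional space $\mathcal W$. It depends analytically on $y,y'\in M$. The supremum over $M^+$ is a norm on $\mathcal W$, and $\|\Omega_{y,y'}\|\asymp\|dF_{y,y'}\|$ for $y,y'\in M^-$.

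Suppose (i) fails along a sequence $(y_n,y_n')$. Pass to a subsequence along which $(y_n,y_n')\to(y,y')$ and $\Omega_{y_n,y_n'}/\|\Omega_{y_n,y_n'}\|\to\Omega\ne0$. After subtracting constants, the functions $F_{y_n,y_n'}/\|\Omega_{y_n,y_n'}\|$ converge in $C^1(M^+)$. The limit has differential $\Omega/(q_yq_{y'})$, so it is analytic and nonconstant. It is constant on $X_\infty$, contradicting Lemma 6.1. The proof in the other variable is identical.

A nonzero element of $\mathcal W$ cannot vanish to infinite order at a point. By finite dimensionality and compactness, there is $m_0$ such that the $m_0$-jet of any $\Omega\in\mathcal W$ at any $x\in X_\infty$ has norm at least $c\|\Omega\|$. Taylor's formula gives
$$\sup_{B_M(x,t)}|\Omega|\ge(c't^{m_0}-Ct^{m_0+1})\|\Omega\|.$$
This proves (ii). ∎

Define a continuous pseudometric on $X_\infty$, and the size of a word $w\in S^*$, by
$$D(x,x')=\max_{y,y'\in Y}|\Delta(y,y';x,x')|,\qquad D(w)=\max_{x,x'\in X_\infty}D(wx,wx').$$

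**Proposition 6.3.** *There are $C,m\ge1$ such that, for $x,x'\in X_\infty$, $y,y'\in Y$ and $w\in S^*$:*

* *(a) $|\Delta(y,y';x,x')|\le Cd(y,y')D(x,x')$.*
* *(b) $D(vx,vx')\le\min(1,C2^{-n})D(x,x')$ for $v\in S^n$.*
* *(c) $D(wx,wx')\le Cd(x,x')D(w)$.*
* *(d) $D(wg)\ge e^{-m|g|}D(w)$ for $g\in S$.*
* *(e) $D(w)>0$.*

*Proof.* Part (a) is Lemma 6.2(i) in the variable $y$. Part (b) follows from (a) and the invariance of $\Delta$, since $v^{-1}Y\subset Y$ has diameter $O(2^{-n})$.

For (c) and (d), let $F=F_{w^{-1}y,w^{-1}y'}$. By invariance, $D(w)$ is the maximum of $\operatorname{osc}_{X_\infty}F$ over $y,y'\in Y$. So Lemma 6.2(i) gives (c).

By (6.1), $F\circ g$ differs on $M^+$ by a constant from $F_{(wg)^{-1}y,(wg)^{-1}y'}$. Hence $\|d(F\circ g)\|\le CD(wg)$. Let $L\ge1$ bound the derivative of $g^{-1}$ on $\mathcal F_\theta$. By (H1), the symmetry of $\theta$ and the bound $|g|\ge1$, we can take $L=e^{C|g|}$.

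For $x\in X_\infty$, the map $g^{-1}$ sends $B_M(gx,t_0/L)$ into $B_M(x,t_0)\subset M^+$. By Lemma 6.2(ii),
$$c(t_0/L)^{m_0}\|dF\|\le L\|d(F\circ g)\|\le CL\,D(wg).$$
Since $\operatorname{osc}_{X_\infty}F\le C\|dF\|$ and $|g|\ge1$, this proves (d).

By (d), it suffices to prove (e) for the empty word. Suppose that $\Delta=0$ on $Y^2\times X_\infty^2$. Lemma 6.1, applied in each variable, gives $\Delta=0$ on $(M^-)^2\times(M^+)^2$. By analyticity, $\Omega_{y,y'}=0$ for all $y,y'\in M$.

Take $g\in S$. Then $F=F_{g^-,g^+}$ is locally constant on the set $M'$ of points of $M$ transverse to both $g^\pm$. This set contains $\Lambda\setminus\{g^\pm\}$. Formula (6.1) gives $\sigma^*(g,g^\mp)=\sigma(g,g^\pm)$, and then
$$F(gx)-F(x)=\sigma(g,g^+)+\sigma(g^{-1},g^-)\ge2\qquad(x\in M').$$
On the other hand, the Zariski closure of $\langle\rho(g)\rangle$ is abelian and has finitely many components. So $\rho(g)^k=\exp\xi$ for some $k\ge1$ and some $\xi$ in its Lie algebra. The elements $\exp(t\xi)$ lie in $\mathsf H^\circ$ and fix $g^\pm$. Thus $\exp(t\xi)x$ is a path in $M'$ from $x$ to $g^kx$. This gives $F(g^kx)=F(x)$, a contradiction. ∎

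We now replace $\sigma$ on $X_\infty$ by a cohomologous cocycle. Put
$$G_*(x)=\langle y_*|x\rangle,\qquad \tau(w,x)=\sigma(w,x)+G_*(wx)-G_*(x).$$
By (6.1),
$$\tau(w,x)-\tau(w,x')=\Delta(w^{-1}y_*,y_*;x,x').\tag{6.2}$$

**Corollary 6.4.** *For real $b\ne0$, the operator $1-\mathcal L_{\delta+ib}$ is invertible.*

*Proof.* Otherwise $P_bf=f$ for some $f\ne0$, by the bound on the essential spectral radius. If $x$ maximizes $|f|$, so does every $wx$. Hence $|f|$ equals its maximum on $X_\infty$. Equality in the triangle inequality shows that $\tilde f=e^{ibG_*}f$ satisfies
$$e^{-ib\tau(w,x)}\tilde f(wx)=\tilde f(x)\qquad(x\in X_\infty,\ w\in S^*).$$
Divide the identities for $x$ and $x'$, take $w=g_*^nv$, and let $n\to\infty$. By (6.2),
$$e^{-ib\Delta(v^{-1}y_*,y_*;x,x')}=\tilde f(x)/\tilde f(x')\qquad(v\in S^*).$$
Taking $v$ empty shows that the right side is $1$. So $b\Delta\in2\pi\mathbb Z$ on $Y^2\times X_\infty^2$. This contradicts $0<D(g_*^n)\to0$. ∎

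## 7. Cancellation at high frequency

Put $\|f\|_b=\|f\|_\infty+\operatorname{Lip}(f)/|b|$.

**Proposition 7.1.** *There are $\eta,A_1,b_0>0$ such that $\|\mathcal L^n_{\delta+ib}\|_b\le|b|^{-\eta}$ whenever $|b|\ge b_0$ and $n\ge A_1\log|b|$.*

The proof occupies this section. We first choose a large integer $N$, and then take $|b|$ large. In §§7.1–7.3, constants denoted $C$ and implied constants are independent of both.

### 7.1. Symbolic setting

Pull functions, $D$ and $\Delta$ back from $X_\infty$ to $\Sigma$ by $\pi$. Let $\mathsf T$ be the shift, and let $[w]$ be the cylinder of the word $w$. Its $D$-diameter is $D(w)$. The operator $P$ acts on bounded Borel functions on $\Sigma$ by $PF(\omega)=\sum_gp_g(\omega)F(g\omega)$.

The consistent weights $\nu[w]=\int p_w\,d\nu$ define the usual Gibbs measure on $\Sigma$, which we again denote by $\nu$. Approximation by functions of finitely many letters shows that it projects to the original $\nu$ and is $P$-invariant. Since $\log p_w$ is uniformly Lipschitz on $X$,
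$$\nu[wu]\asymp\nu[w]\nu[u],\qquad\nu[g]\asymp e^{-\delta|g|}\quad(g\in S).\tag{7.1}$$

Let $\tilde h=he^{\delta G_*}$, so that $p_w(x)=e^{-\delta\tau(w,x)}\tilde h(wx)/\tilde h(x)$. By (5.3), the functions
$$\sum_{w\in S^n}e^{-\delta\tau(w,\cdot)}=\tilde h\,P^n(1/\tilde h)$$
converge on $X_\infty$ to a positive multiple of $\tilde h$. By (6.2), $\log\tilde h$ is therefore $\delta$-Lipschitz for $D$. Hence
$$|\log p_w(\omega)-\log p_w(\omega')|\le3\delta D(\omega,\omega').\tag{7.2}$$

Put $k_w=p_we^{-ib\tau(w,\cdot)}$ and $KF(\omega)=\sum_{g\in S}k_g(\omega)F(g\omega)$. Then $K(e^{ibG_*}f)=e^{ibG_*}P_bf$. For large $|b|$, (6.2) and (7.2) give
$$|k_w(\omega)-k_w(\omega')|\le2|b|D(\omega,\omega')\,p_w(\omega).\tag{7.3}$$

### 7.2. Atoms

An *atom* is a word $w$ with $|b|D(w)\le1$ such that no proper prefix has this property. We use the same name for its cylinder. By Proposition 6.3(b) and (e), for large $|b|$ the atoms partition $\Sigma$ and have lengths between $1$ and $2\log|b|$.

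Put $\beta=2^{-N/2}$. Call an atom *good* if $|b|D(w)\ge\beta$.

By Proposition 6.3(a) and (c), the function
$$(y,y',x,x')\longmapsto\Delta(y,y';wx,wx')/D(w)$$
is Lipschitz on $Y^2\times X_\infty^2$, uniformly in $w$. Its maximum modulus is $1$. Fix $r_0>0$ such that moving each variable by at most $r_0$ changes it by at most $1/2$.

By compactness, there is a finite set $\mathcal U\subset S^*$ such that every $r_0$-ball in $X_\infty$ contains $uX_\infty$ for some $u\in\mathcal U$. This set is independent of $N$.

For all large $N$ there is a finite set $\mathcal V\subset S^N$ such that $\{v^{-1}y_*:v\in\mathcal V\}$ is $r_0$-dense in $Y$. Indeed, a word $v$ can be padded on the left by $g_*$ without changing $v^{-1}y_*$.

It follows that for every good atom $w$ there are $v_1,v_2\in\mathcal V$ and $u_1,u_2\in\mathcal U$ with
$$\beta/2\le\big|b\,\Delta(v_1^{-1}y_*,v_2^{-1}y_*;\omega,\omega')\big|\le1\qquad(\omega\in[wu_1],\ \omega'\in[wu_2]).\tag{7.4}$$
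In particular, $v_1\ne v_2$.

A *selection* is a union $J$ of cylinders $[wu]$, with $w$ a good atom and $u\in\mathcal U$, using at most one cylinder for each $w$. It is *full* if it uses one for every good atom. For large $N$ we have the following property.

$(*)$ *If $w'$ is an atom and $v\in S^N$, then $[vw']$ lies in one atom, and $1_J$ is constant on $[vw']$ for every selection $J$.*

Indeed, $|b|D(vw')\le C\beta^2\le1$ by Proposition 6.3(b), which gives the first assertion. By Proposition 6.3(d), each cylinder of $J$ satisfies $|b|D(wu)\ge\beta/C$. For large $N$ it therefore cannot be contained in $[vw']$. Since cylinders are nested or disjoint, the second assertion follows.

### 7.3. The inductive step

Put
$$c_1=\frac{\beta^2}{300}\min_{v\in\mathcal V}\inf p_v\in(0,\tfrac12).$$
This constant does not depend on $b$. Call $(f,\Phi,J)$ *admissible* if $J$ is a selection, $\Phi:\Sigma\to(0,1]$ is constant on atoms, and
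$$|f|^2\le(1-c_11_J)\Phi,\qquad|f(\omega)-f(\omega')|\le3|b|D(\omega,\omega')\sqrt{\Phi(\omega)}.$$
The second inequality is required only for $\omega,\omega'$ in the same atom.

**Lemma 7.2.** *Let $N$ be large and let $(f,\Phi,J)$ be admissible. On each atom, let $\Phi'$ be the supremum over that atom of $P^N((1-c_11_J)\Phi)$. Then $(K^Nf,\Phi',J')$ is admissible for some full selection $J'$, and*
$$\Phi'\le e^{3\delta/|b|}P^N((1-c_11_J)\Phi).\tag{7.5}$$

*Proof.* Fix an atom $w$. By $(*)$, for each $v\in S^N$ the function $(1-c_11_J)\Phi$ has a constant value $m_v^2$ on $[vw]$, where $m_v>0$. So (7.5) follows from (7.2).

By Cauchy–Schwarz, $|K^Nf|\le\sum_vp_vm_v\le\sqrt{\Phi'}$ on $[w]$. For $\omega,\omega'\in[w]$, admissibility and Proposition 6.3(b) give
$$|f(v\omega)-f(v\omega')|\le C\beta^2|b|D(\omega,\omega')\,m_v\le C\beta^2m_v.\tag{7.6}$$
Together with (7.3), this yields
$$|K^Nf(\omega)-K^Nf(\omega')|\le(2+C\beta^2)|b|D(\omega,\omega')\sqrt{\Phi'(\omega)}.$$
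For large $N$, this is the required regularity.

Now let $w$ be good, and take $v_i,u_i$ as in (7.4). We claim that at every point of one of the cylinders $[wu_1]$, $[wu_2]$, there is $i\in\{1,2\}$ with
$$|K^Nf|\le\sum_vp_vm_v-\frac{\beta^2}{300}p_{v_i}m_{v_i}.\tag{7.7}$$
This is clear if, for some $i$, we have $|f|\le\frac34m_{v_i}$ throughout $[v_iw]$.

Otherwise (7.6) gives $f(v_i\omega)/f(v_i\omega')=1+O(\beta^2)$ for $\omega,\omega'\in[w]$ and both $i$. Put $z_i(\omega)=k_{v_i}(\omega)f(v_i\omega)$. Compare the argument of $z_1/z_2$ at a point of $[wu_1]$ with its argument at a point of $[wu_2]$. By (6.2) and (7.4), they differ by at least $\beta/4$ in $\mathbb R/2\pi\mathbb Z$, if $N$ is large. So on one of the two cylinders, the angle between $z_1$ and $z_2$ is everywhere at least $\beta/8$.

For nonzero complex numbers at angle $t\in[0,\pi]$,
$$|z_1+z_2|\le|z_1|+|z_2|-\sin^2(t/2)\min(|z_1|,|z_2|).$$
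Since $\sin^2(\beta/16)\ge\beta^2/300$ and $|z_i|\le p_{v_i}m_{v_i}$, this proves (7.7).

Write the right side of (7.7) as $\sum_vp_v\chi_vm_v$, where $\chi_{v_i}=1-\beta^2/300$ and all other $\chi_v$ equal $1$. On the chosen cylinder, Cauchy–Schwarz gives
$$|K^Nf|^2\le\Big(\sum_vp_v\chi_v^2\Big)\Big(\sum_vp_vm_v^2\Big)\le(1-c_1)\Phi'.$$
Let $J'$ be the union of the chosen cylinders. ∎

### 7.4. Iteration

Let $(f_0,1,\emptyset)$ be admissible, and put $n=\lceil\log|b|\rceil$. Apply Lemma 7.2 repeatedly to obtain full selections $J_1,J_2,\dots$. Use (7.5), the identity $\chi\,P^jF=P^j((\chi\circ\mathsf T^j)F)$, and the $P$-invariance of $\nu$. For large $|b|$, they give
$$\int|K^{(n+1)N}f_0|^2d\nu\le2\int\prod_{k=1}^n(1-c_11_{J_k}\circ\mathsf T^{kN})\,d\nu.\tag{7.8}$$

Let $w_k(\omega)$ be the atom containing $\mathsf T^{kN}\omega$, and let $t_k=kN+\operatorname{length}(w_k)$. The $t_k$ are bounded stopping times for the filtration by initial letters. Let $I_k$ be the indicator that $w_k$ is good. It is determined by the first $t_k$ letters.

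By $(*)$, we have $t_k\le t_{k+1}$, and $1_{J_k}\circ\mathsf T^{kN}$ is determined by the first $t_{k+1}$ letters. By (7.1) and fullness, the conditional probability that $\mathsf T^{kN}\omega\in J_k$, given the first $t_k$ letters, is at least $c_2I_k$. Here $c_2\in(0,1)$ is independent of $b$. Conditioning successively at $t_n,t_{n-1},\dots,t_1$ gives
$$\int\prod_{k=1}^n\frac{1-c_11_{J_k}\circ\mathsf T^{kN}}{(1-c_1c_2)^{I_k}}\,d\nu\le1.$$
So the integral on the right of (7.8) is at most
$$(1-c_1c_2)^{n/2}+\nu\Big\{\sum_{k=1}^n(1-I_k)>n/2\Big\}.\tag{7.9}$$

We now bound the last probability. If $t_k=t$, then $\omega_t$ is the last letter of $w_k$. Minimality of $w_k$ and Proposition 6.3(d) give
$$e^{-m|\omega_t|}\le|b|D(w_k)\le1.$$
This has two consequences.

* If $w_k$ is not good, then $e^{-m|\omega_t|}<\beta$, so $|\omega_t|>N/(3m)$.
* If $k<k'$ and $t_k=t_{k'}=t$, then Proposition 6.3(b) gives $D(w_k)\le e^{-(k'-k)}D(w_{k'})$ for large $N$. So at most $1+m|\omega_t|\le2m|\omega_t|$ indices $k$ have $t_k=t$.

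Since $t_n\le n(N+2)$, we conclude that
$$\sum_{k=1}^n(1-I_k)\le2m\sum_{t=1}^{n(N+2)}Z_t,\qquad Z_t=|\omega_t|\,1_{\{|\omega_t|>N/(3m)\}}.$$

Let $\varepsilon_1=\min(1,(\delta-\delta_0)/3)$. By (7.1), the conditional expectation of $e^{\varepsilon_1Z_t}$, given the preceding letters, is at most
$$1+C\sum_{g\in S,\ |g|>N/(3m)}e^{-(\delta-\varepsilon_1)|g|}\le1+C'e^{-\varepsilon_1N/(3m)},$$
with $C'$ independent of $N$ and $b$. By Markov's inequality, the probability in (7.9) is at most
$$\exp\Big(-\frac{\varepsilon_1n}{4m}+C'n(N+2)e^{-\varepsilon_1N/(3m)}\Big).$$

Now fix $N$ so large that all earlier requirements hold and this bound is at most $e^{-\varepsilon_1n/(8m)}$. We obtain $\eta_1\in(0,1)$, independent of $b$ and $f_0$, with
$$\int|K^{(n+1)N}f_0|\,d\nu\le C|b|^{-\eta_1}.\tag{7.10}$$

### 7.5. Return to the Lipschitz norm

Let $f\in\operatorname{Lip}(X)$ satisfy $\|f\|_b\le1$, and put $n_0=\lceil2\log_2|b|\rceil$. The function $e^{ibG_*}f$ is $C|b|$-Lipschitz on $X_\infty$. On $\Sigma$, it is therefore within $C/|b|$ of a function $\hat f$ of the first $n_0$ letters with $|\hat f|\le1$.

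By (7.3), $(K^{n_0}\hat f,1,\emptyset)$ is admissible. With $n_1=n_0+(n+1)N$, estimate (7.10) gives
$$\int|P_b^{n_1}f|\,d\nu\le C|b|^{-\eta_1}.$$
By (5.2), $|P_b^{n_1}f|$ has Lipschitz norm at most $C|b|$ on $X$. By (5.3), for a suitable $n_2=O(\log|b|)$, we have on all of $X$
$$|P_b^{n_1+n_2}f|\le P^{n_2}|P_b^{n_1}f|\le C|b|^{-\eta_1}+C\vartheta^{n_2}|b|\le C'|b|^{-\eta_1}.$$
Applying (5.2) once more gives $\|P_b^jf\|_b\le C|b|^{-\eta_1}$ for all $j\ge n_0+n_1+n_2$. This threshold is $O(\log|b|)$. Conjugating by $h$ proves Proposition 7.1, with $\eta=\eta_1/2$. ∎

## 8. Completion of the proof

**Proof of part (1).** Let $|b|$ be large and put $n=\lceil2A_1\log|b|\rceil$. On the disc $|s-(\delta+ib)|\le\varepsilon_1$ we have $\|\mathcal L_s\|_b\le C$, with $C\ge1$ independent of $b$. So the subharmonic function $s\mapsto\log\|\mathcal L_s^n\|_b$ is at most $C'\log|b|$ on the disc. On the vertical diameter it is at most $-\frac\eta2\log|b|$, by Proposition 7.1.

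Apply the two-constants theorem in each half-disc. The harmonic measure of the diameter, seen from $a+ib$, tends to $1$ as $a\to\delta$. So there is $\varepsilon>0$, independent of $b$, such that
$$\|\mathcal L_{a+ib}^n\|_b\le|b|^{-\eta/4}\le\tfrac12\qquad(|a-\delta|\le\varepsilon).$$
The Neumann series gives $\|(1-\mathcal L_{a+ib})^{-1}\|_b\le2nC^n\le|b|^{C''}$.

For the remaining bounded range of $b$, use Corollary 6.4, the analysis near $s=\delta$ in §5, and compactness. After decreasing $\varepsilon$, the operator $1-\mathcal L_s$ is invertible throughout $|\operatorname{Re}s-\delta|\le\varepsilon$, except at $s=\delta$.

In this strip, $\ell_s$ and the sum over $R_0$ are bounded, and $\|u_s\|_{\rm Lip}=O(1+|s|)$. So (5.4) gives the continuation and the polynomial bound. For $\delta+\varepsilon\le\operatorname{Re}s\le\delta+1$, the series $Q$ is bounded by absolute convergence. The residue is given by (5.5). ∎

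**Proof of part (2).** We use Landau's smoothing argument. Decrease $\varepsilon$ so that $\varepsilon<\delta$ and part (1) holds up to and including the line $\operatorname{Re}s=\delta-\varepsilon$. Fix an integer $k>A+1$. Mellin inversion and a shift of contour give
$$\begin{aligned}\mathcal N_k(x):=\frac1{k!}\sum_\gamma(x-e^{|\gamma|})_+^k&=\frac1{2\pi i}\int_{\operatorname{Re}s=\delta+1}\frac{Q(s)\,x^{s+k}}{s(s+1)\cdots(s+k)}\,ds\\&=\frac{c_\phi\,x^{\delta+k}}{(\delta+1)\cdots(\delta+k)}+O(x^{\delta+k-\varepsilon}).\end{aligned}$$
The function $\mathcal N_0(x)=\#\{\gamma:e^{|\gamma|}\le x\}$ is nondecreasing. It therefore lies between the $k$-th backward and forward difference quotients of $\mathcal N_k$ with step $y$. For $0<y<x/(2k)$, this gives
$$\mathcal N_0(x)=c_\phi x^\delta+O(yx^{\delta-1}+y^{-k}x^{\delta+k-\varepsilon}).$$
Take $y=x^{1-\varepsilon/(k+1)}$ and $x=e^T$. This proves the counting formula, with $\varepsilon/(k+1)$ in place of $\varepsilon$.

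For the weighted statement, we may assume $f\ge0$. Define $\bar f$ on $\overline\Gamma$ by $\bar f=f$ on $\Lambda$, by $\bar f(\gamma)=f(U_\theta(\gamma))$ if $a(\gamma)\ge1$, and by $\bar f=0$ on the remaining finite set. The top eigenline of a symmetric matrix is a Lipschitz function of the matrix when the spectral gap is bounded below. So $\bar f$ is $d$-Lipschitz, with norm $O(\|f\|_{\rm Lip})$.

Formula (5.4) holds for $Q_f(s)=\sum_\gamma\bar f(\gamma)e^{-s|\gamma|}$, after weighting the sum over $R_0$ by $\bar f$ and replacing $u_s(x)$ by
$$\sum_{g\in S_0}e^{-s\sigma(g,x)}\bar f(gx).$$
By Proposition 4.1(d), the preceding arguments apply to $Q_f$, with bounds proportional to $\|f\|_{\rm Lip}$.

The residue of $Q_f$ at $\delta$ is $\delta c_\phi\lim_{s\downarrow\delta}Q_f(s)/Q(s)$. We have shown that $Q(\delta)=\infty$. So Patterson's construction and the uniqueness theorem [CZZ2, §3 and Theorem 1.4] show that the probability measures $m_s/Q(s)$ of §3 converge to $\mu_\phi$ as $s\downarrow\delta$. The limit is therefore $\int f\,d\mu_\phi$. ∎

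Part (3) was proved in §5. This completes the proof of Theorem B, and hence of Theorem A.
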